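\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern,microtype,amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\one}{\mathbf 1}
\newcommand{\T}{^{\mathsf T}}
\newcommand{\tO}{\widetilde O}
\newcommand{\tOm}{\widetilde\Omega}
\DeclareMathOperator{\tr}{tr}
\title{Nearly Space-Optimal Spectral Sparsification in Weighted Turnstile
Streams at Every Accuracy Level}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We determine, up to polylogarithmic factors, the memory needed to compute a
$(1+\epsilon)$-spectral sparsifier of an $n$-vertex graph in one pass over a
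stream of increments and decrements to polynomially bounded edge weights.
Chen, Khanna and Li gave a linear sketch with $\tO(n^{6/5}\epsilon^{-4})$
measurements. Their lower bound, $n^{21/20-o(1)}$, applies only to a restricted
class called incidence sketches. We show that for all $n^{-1/2}\le\epsilon\le1$
the answer is
\[
 \widetilde\Theta\bigl(n^{6/5}\epsilon^{-4/5}+n\epsilon^{-2}\bigr)
 \quad\text{bits}.
\]
The lower bound holds for every streaming algorithm, linear or not, on streams
of polynomial length. Its first term also bounds the number of measurements of
every real linear sketch. Thus the exponent $6/5$ is optimal, although
near-linear space suffices for unweighted spectral sparsifiers and for weighted
cut sparsifiers.

The algorithm's sketch can be viewed as an analogue, for real potentials, of the
two-sided cut measurement of Chao, Cen, Ma and Wang. This measurement turns $b$ numbers per vertex into
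$b^2$ numbers per potential. The lower bound shows that, on a random cycle of
cliques, no linear sketch improves on this quadratic gain.
\end{abstract}

\tableofcontents

\section{Introduction}

A spectral sparsifier is a sparse graph whose Laplacian quadratic form is close
to that of a given graph~\cite{ST11}. It approximately preserves all cut values,
effective resistances and solutions of Laplacian systems. Every weighted graph
on $n$ vertices has one with $O(n/\epsilon^2)$ edges~\cite{BSS12}.

Edge weights are often running totals, such as the traffic between two hosts.
An update then reveals a change in a weight but not the weight itself. An
algorithm with little memory cannot tell whether the updated edge is light or
heavy, so it cannot sort edges into weight classes and treat each class as an
unweighted graph. This paper determines the price of that difficulty.

Let $V=[n]$ and $N=\binom n2$. A \emph{turnstile stream} starts from
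$w=0\in\mathbb Z^N$, and each update adds an integer to the weight $w_f$ of one
pair $f$. The stream is \emph{legal} if all weights stay in $[0,n^c]$, where $c$
is a fixed constant. For $f=uv$ with $u<v$, put $\chi_f=e_u-e_v$, and let
$L_w=\sum_fw_f\chi_f\chi_f\T$. A vector $\tilde w\ge0$ is an
\emph{$\alpha$-approximation} of $w$ if
\[
 L_w\preceq L_{\tilde w}\preceq\alpha L_w .
\]
At the end of the stream the algorithm must output a
$(1+\epsilon)$-approximation. Our algorithm outputs a sparse reweighted
subgraph. Our lower bounds require neither sparsity nor a subgraph.

\subsection{Prior algorithms, lower bounds, and the unresolved exponent}

For unweighted graphs, Ahn, Guha and McGregor obtained cut sparsifiers from
linear sketches of size $\tO(n/\epsilon^2)$~\cite{AGM12}. Kapralov, Lee, Musco,
Musco and Sidford did the same for spectral sparsifiers~\cite{KLMMS17}. These
methods allow weights when each edge is inserted and deleted together with its
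whole weight.

Chen, Khanna and Li studied general weight updates~\cite{CKL22}. For cut
sparsifiers they used $\tO(n/\epsilon^3)$ measurements, and Lin, Mirrokni and
Woodruff recently reached $\tO(n/\epsilon^2)$ space~\cite{LMW26}. For spectral
sparsifiers, Chen, Khanna and Li used
\[
 \tO(n^{6/5}\epsilon^{-4})
\]
measurements. They also proved that $n^{21/20-o(1)}$ measurements are necessary
for some constant approximation factor when the sketch is an \emph{incidence
sketch}, a type in which each measurement involves the edges at one vertex. The
two exponents differ, and the lower bound does not apply to other sketches or to
nonlinear algorithms. The problem is therefore the following.
\begin{quote}
Does spectral sparsification in weighted turnstile streams require superlinear
space, and if so, what is the exponent?
\end{quote}

\subsection{Matching space bounds at every accuracy level}

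Throughout, $n$ is sufficiently large, and $\tO$ and $\tOm$ hide factors
$\log^{O(1)}n$.

\begin{theorem}[Space lower bound]\label{thm:lower}
Let $n^{-1/2}\le\epsilon\le1$. A one-pass algorithm that outputs a
$(1+\epsilon)$-approximation with probability at least $2/3$ on every legal
stream needs
\[
 \tOm\bigl(n^{6/5}\epsilon^{-4/5}+n\epsilon^{-2}\bigr)
\]
bits. This holds for $c=24$ and streams of at most $n^5$ updates.
\end{theorem}

The second term is known~\cite{ACK16}. The first term is the main result of the
paper.

\begin{theorem}[Matching algorithm]\label{thm:upper}
Let $n^{-1/2}\le\epsilon\le1$, and let $c$ be any constant. There is a linear
sketch occupying
\[
 \tO\bigl(n^{6/5}\epsilon^{-4/5}+n\epsilon^{-2}\bigr)
\]
bits, including its random seeds, from which a $(1+\epsilon)$-approximation can
be recovered with probability at least $1-1/n$. The output is a reweighted
subgraph with $O(n/\epsilon^2)$ edges.
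\end{theorem}

At constant accuracy the space is $\widetilde\Theta(n^{6/5})$. At
$\epsilon=n^{-1/5}$, where the earlier upper bound becomes quadratic, it is
$\widetilde\Theta(n^{7/5})$. The two terms meet at $\epsilon=n^{-1/6}$. For
smaller $\epsilon$, weight updates cost only logarithmic factors more than
unweighted updates.

\subsection{Extension to real measurements and coarse approximations}

A \emph{linear sketch with $d$ measurements} draws a matrix
$\Phi\in\R^{d\times N}$ independently of $w$ and computes its answer from $\Phi$
and $\Phi w$. Precision is unlimited.

\begin{theorem}[Arbitrary sketches and large factors]\label{thm:linear}
Consider linear sketches that succeed with probability at least $2/3$ on every
real weight vector in $[n^{-10},n]^N$.
\begin{enumerate}
\item For $n^{-1/2}\le\epsilon\le1$, a $(1+\epsilon)$-approximation needs
$\tOm(n^{6/5}\epsilon^{-4/5})$ measurements.
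\item For $2\le\alpha\le\sqrt n$, an $\alpha$-approximation needs
$\tOm(n^{6/5}\alpha^{-2/5})$ measurements. The same bound holds in bits for
streaming algorithms on the streams of Theorem~\ref{thm:lower}.
\end{enumerate}
\end{theorem}

In particular, $\tO(n)$ space forces an approximation factor $\tOm(\sqrt n)$. We
do not claim a matching algorithm for polynomially large $\alpha$, and we do not
determine the logarithmic factors.

\subsection{Model conventions and organization}

Space means the memory kept between updates. Streams are fixed independently of
the algorithm's coins. The lower bounds allow free random bits and unlimited
computation. We write $\log$ for the binary logarithm, $C$ for sufficiently
large constants, and $\|x\|_{A^{-1}}^2=x\T A^{-1}x$. The effective resistance of
an edge $f$ is $R_w(f)=\chi_f\T L_w^+\chi_f$, and its \emph{leverage} is
$w_fR_w(f)\le1$.

Section~\ref{sec:overview} explains where the exponents come from.
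Section~\ref{sec:algorithm} proves Theorem~\ref{thm:upper}.
Section~\ref{sec:hiding} contains the main inequality about arbitrary
measurements, and Section~\ref{sec:lower} derives Theorems~\ref{thm:lower}
and~\ref{thm:linear} from it. The appendices contain two standard probability
facts, a recovery subroutine, and a comparison with earlier work.

\section{Technical Overview: A Quadratic Gain and Its Optimality}
\label{sec:overview}

\subsection{Algorithm design: two-sided measurements of potentials}

Chao, Cen, Ma and Wang~\cite{CCMW26} let each vertex $u$ store $y_u=HXe_u$,
where $X$ is the adjacency matrix and $H$ is a short matrix with columns $h_u$.
Over $\mathbb F_2$, summing $h_uy_u\T+y_uh_u\T$ over one side of a cut cancels
the internal edges. What remains is the matrix of crossing edges, compressed by
$H$ on both sides.

The same identity works over the reals, with a potential $\phi\in\R^V$ in place
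of the cut. If $X$ is antisymmetric, then
\begin{equation}\label{eq:two-sided}
 \sum_u\phi_u\bigl(h_uy_u\T+y_uh_u\T\bigr)=HX_\phi H\T,
 \qquad (X_\phi)_{uv}=X_{uv}(\phi_v-\phi_u).
\end{equation}
Our sketch can be written in this form: $X$ holds the weights with random signs,
and $H$ hashes the vertices into $b$ buckets. Each vertex stores $b$ numbers, but the right side
of~\eqref{eq:two-sided} spreads the edges over $b^2$ entries. An edge therefore
competes with only about a $b^{-2}$ fraction of the others. Averaging electrical
flows shows that this exposes every edge whose leverage exceeds a constant times
$\sqrt n\,b^{-5/2}+b^{-1}$. Sparsification needs the threshold to be about
$\epsilon^2$, which gives $b\approx n^{1/5}\epsilon^{-4/5}+\epsilon^{-2}$.

\subsection{A matching limit for arbitrary measurements}

Place the vertices at random in $\ell$ cells around a cycle. Give noisy weights
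of order one to the \emph{short} pairs, those in equal or adjacent cells, as
in~\cite{FKN21,CKL22}. Fix any $d$ measurements and put $\tau\approx d/n^2$. We
show that, when $\ell\tau$ is small, a typical extra edge of unit weight has
squared signal-to-noise ratio $\tO(\ell\tau+\ell^3\tau^2)$. For $d=nb$, the
factor $\tau^2$ is the gain $b^2$ from~\eqref{eq:two-sided}.

The reason is that arbitrary measurements behave like vertex summaries. A
decoder may combine measurements using the cell positions. Suppose the
combination is a low-degree function of those positions. Then the coefficient
that it puts on a pair $uv$ is, on average, close to a term not involving the
position of $u$ plus a term not involving the position of $v$. Such a sum
telescopes along a path of cells, as $\phi_v-\phi_u$ does
in~\eqref{eq:two-sided}. It cannot be large on long pairs and very small on
short ones. The trace method then removes the degree restriction.

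\subsection{Balancing the parameters and passing to memory}

Take $\ell$ slightly below $1/\tau$. An edge of weight $t=\ell^{-1/2}$ is then
hidden. A potential that varies smoothly around the cycle has energy about
$n^2/\ell^3$ on the short pairs. Add $K\approx\epsilon^{-2}$ hidden edges with
noisy weights of order $t$. Their total energy is about $Kt$, and it remains
uncertain by about $\sqrt K\,t$. The sketch fails if $Kt\ge n^2/\ell^3$, which
rearranges to $d\lesssim n^{6/5}\epsilon^{-4/5}$.

For a nonlinear algorithm with $S$ bits, we first insert many large random
weight vectors and then remove their sum. Conditional on the intermediate memory
states, the answer depends essentially on $O(S+\log n)$ real measurements of the
final weights.

\section{A Nearly Optimal Algorithm from Vertex Summaries}
\label{sec:algorithm}

In this section $x$ denotes a nonnegative integer weight vector with entries at
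most $n^{O(1)}$, and $x^2$ denotes its coordinatewise square.

\subsection{The squared-weight recovery interface}

A \emph{sign pattern} is an antisymmetric matrix
$\Sigma\in\{0,\pm1\}^{n\times n}$. It defines the matrix
$X_{uv}=\Sigma_{uv}x_{uv}$. Random signs add weights in quadrature, so the column
sums of $X$ expose edges that matter in the graph $x^2$. Call an edge $f$
\emph{square-heavy} in $x$ if $x_f^2R_{x^2}(f)\ge1/2$.

\begin{lemma}[Recovery of square-heavy edges]\label{lem:square}
There is a random list of $\log^{O(1)}n$ sign patterns, described by
$\log^{O(1)}n$ bits, with the following property. For each fixed $x$, with
probability at least $1-n^{-10}$, the column sums of the resulting matrices
yield integers $0\le\hat x_f\le x_f$ such that $\hat x_f\ge x_f/2$ for every
square-heavy edge $f$.
\end{lemma}

This is the method of~\cite{KLMMS17} applied to squared weights, as
in~\cite{CKL22}. Appendix~\ref{app:square} proves the version stated here.

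\subsection{Recovering edges of large leverage}

Assign the vertices independently and uniformly to buckets $V_1,\dots,V_b$,
where $b\le n$. Let $H\in\{0,1\}^{b\times n}$ be the bucket indicator matrix. A
\emph{bank} stores this assignment, a list of patterns from
Lemma~\ref{lem:square}, and the vector $y_u=HXe_u$ for every pattern and vertex.
It is linear in $x$ and occupies $\tO(nb)$ bits.

Consider the subgraph induced by $U=V_i\cup V_j$, allowing $i=j$. For $u\in U$,
its column sum at $u$ is the sum of the coordinates of $y_u$ indexed by
$\{i,j\}$. One bank therefore lets us run Lemma~\ref{lem:square} on all these
subgraphs. Its decoder combines column sums with potentials, so it reads the
block of~\eqref{eq:two-sided} indexed by $\{i,j\}$. For each pair we keep the
estimate obtained from the buckets of its own endpoints.

\begin{lemma}[Large leverage becomes square-heavy]\label{lem:flow}
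Let $e=uv$ satisfy $x_eR_x(e)>23\sqrt n\,b^{-5/2}+6/b$, and let $U$ be the union
of the buckets of $u$ and $v$. With probability at least $1/2$, the edge $e$ is
square-heavy in the subgraph induced by $U$.
\end{lemma}

\begin{proof}
Fix the buckets of $u$ and $v$. Every other vertex lies in $U$ independently
with the same probability $p\le2/b$. Let $\mathcal B$ be the event that $e$ is
not square-heavy in $U$, and suppose $\Pr(\mathcal B)>1/2$.

On $\mathcal B$, the effective conductance between $u$ and $v$ in the squared
subgraph exceeds $2x_e^2$. It still exceeds $x_e^2$ after $e$ is removed. The
corresponding unit electrical flow $\mu$ avoids $e$ and satisfies
$\sum_f\mu_f^2/x_f^2\le x_e^{-2}$. An electrical flow is acyclic, so it is a
convex combination of simple paths. Hence $|\mu_f|\le1$, the sum of all
$|\mu_f|$ is at most $|U|$, and the sum over edges meeting $\{u,v\}$ is $2$. For
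any edge set $F$, Cauchy--Schwarz gives
\begin{equation}\label{eq:flow}
 x_e\sum_{f\in F}\frac{\mu_f^2}{x_f}
 \le x_e\Bigl(\sum_f\frac{\mu_f^2}{x_f^2}\Bigr)^{1/2}
        \Bigl(\sum_{f\in F}\mu_f^2\Bigr)^{1/2}
 \le\Bigl(\sum_{f\in F}|\mu_f|\Bigr)^{1/2}.
\end{equation}

The average $\bar\mu=\E[\mu\mid\mathcal B]$ is a unit flow from $u$ to $v$, and
$\bar\mu_f^2\le\Pr(f\subseteq U\mid\mathcal B)\,\E[\mu_f^2\mid\mathcal B]$. The
probability here is at most $2p$ if $f$ meets $\{u,v\}$, and at most $2p^2$
otherwise. Also $\E[|U|\mid\mathcal B]\le2(2+pn)\le8n/b$.
Apply~\eqref{eq:flow} to these two classes of edges. Since resistance is the
minimum energy of a unit flow,
\[
 x_eR_x(e)\le x_e\sum_f\frac{\bar\mu_f^2}{x_f}
 \le2p^2\sqrt{8n/b}+2\sqrt2\,p\le23\sqrt n\,b^{-5/2}+6/b ,
\]
a contradiction.
\end{proof}

\subsection{The algorithm and its memory use}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
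Put
\[
 I=\lceil12\log n\rceil,\qquad \eta=\frac{\epsilon}{10I},\qquad
 \theta=\frac{\eta^2}{C\log n},\qquad
 b=\Bigl\lceil(46\sqrt n/\theta)^{2/5}+12/\theta\Bigr\rceil .
\]
The threshold in Lemma~\ref{lem:flow} is then at most $\theta$. If $b>n$, store
all weights, which takes $\tO(nb)$ bits.

\emph{Decoding.} The decoder has a known vector $k$ and an unknown residual
vector $x$. Initially $k=0$ and $x=w$. Each of $I$ stages has two steps.
\begin{enumerate}
\item Repeat $C\log n$ times with fresh banks: compute $\hat x$ from a bank of
$x$, add $\hat x$ to $k$, and subtract it from $x$.
\item Replace $x_f$ by $2s_fx_f$, where the $s_f$ are fresh $O(\log n)$-wise
independent fair bits.
\end{enumerate}
At all times $x$ equals a known diagonal matrix times $w$, minus a known vector.
The diagonal matrix depends only on the bits $s_f$ of earlier stages. We draw
these bits in advance, keep banks of the correspondingly scaled copies of $w$
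during the stream, and subtract the known vector when decoding. The entries of
$x$ stay nonnegative integers at most $2^In^c$.

\emph{Correctness.} Step~1 does not change $k+x$. Call $f$ \emph{large} if
$x_fR_{k+x}(f)>\theta$. As $R_x(f)\ge R_{k+x}(f)$, Lemmas~\ref{lem:square}
and~\ref{lem:flow} show that each repetition removes at least half of the
residual weight of a large edge with conditional probability at least
$1/2-o(1)$. An edge is no longer large after $\lceil\log(1/\theta)\rceil=
O(\log n)$ such reductions. So no large edge survives Step~1, except with
probability $n^{-7}$. This bound includes all failures of
Lemma~\ref{lem:square}.

In Step~2 each matrix $2s_fx_f\chi_f\chi_f\T$ is at most $2\theta L_{k+x}$. By
Fact~\ref{fact:sampling}, the new Laplacian $L_{k+x}$ lies between $1-\eta$ and
$1+\eta$ times the old one. After $I$ stages $x=0$, except with probability
$N2^{-I}$. Therefore
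$e^{-\epsilon/9}L_w\preceq L_k\preceq e^{\epsilon/10}L_w$, and $k$ is supported
on edges of $w$. By~\cite{BSS12}, $k$ has a reweighted subgraph with
$O(n/\epsilon^2)$ edges that is a $(1+\epsilon/4)$-approximation of $k$. Output
it multiplied by $e^{\epsilon/9}$.

\emph{Memory.} There are $O(\log^2n)$ banks of $\tO(nb)$ bits each, and
$nb=\tO(n^{6/5}\epsilon^{-4/5}+n\epsilon^{-2})$.
\end{proof}

\section{A Matching Limit on Arbitrary Linear Measurements}
\label{sec:hiding}

Let $\Phi\in\R^{d\times N}$ have orthonormal rows, with $d\ge1$, and let $a_f$
be its column for the pair $f$. Thus $\sum_fa_fa_f\T=I$. Put
\[
 \zeta=n^{-20},\qquad \tau=C_0\,d\log^4n/n^2,
\]
where $C_0$ is a large absolute constant. Let $\ell=2^{J+1}\ge4$, and choose
positions $\pi(u)\in\mathbb Z_\ell$ independently and uniformly. A pair $uv$ is
\emph{short} if $\pi(u)-\pi(v)\in\{0,\pm1\}$. Define
\[
 A=\zeta I+\sum_{f\text{ short}}a_fa_f\T .
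\]
This is the covariance of the sketch when every pair carries noise of variance
$\zeta$ and every short pair carries additional noise of variance one.

\begin{theorem}[Most edges are hidden]\label{thm:hiding}
Suppose $\ell\tau\le\log^{-3}n$. There are a set $E_0$ of at least $0.999N$
pairs, not depending on $\pi$, and an event $\mathcal G$, determined by $\pi$
and of probability at least $1-n^{-9}$, such that
\begin{align}
 \sum_{f\in E_0}a_fa_f\T&\preceq\Gamma\ell^3A
   &&\text{on }\mathcal G,\label{eq:growth}\\
 \E\bigl[\one_{\mathcal G}\,\|a_e\|_{A^{-1}}^2\bigr]
   &\le\Gamma(\ell\tau+\ell^3\tau^2)
   &&\text{for every }e\in E_0.\label{eq:edge}
\end{align}
Here $\Gamma=\log^{O(1)}n$, with an absolute exponent.
\end{theorem}

The hypothesis implies $\ell\le n^2$, so $J=O(\log n)$. The proof first discards
pairs that the sketch measures too precisely. It then compares cliques with
paths of smaller cliques, and finally follows one edge through all scales.

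\subsection{Removing exposed pairs}

\begin{lemma}[Uniformly small leverage]\label{lem:clean}
There is a set $E_0$ of at least $0.999N$ pairs with the following property for
every $0\le i\le J$. Give the vertices independent uniform labels in $[2^i]$,
and let $B=\zeta I+\sum a_fa_f\T$, summed over the pairs of $E_0$ whose
endpoints have equal labels. With probability at least $1-n^{-10}$, all these
pairs satisfy $\|a_f\|_{B^{-1}}^2\le2^i\tau$.
\end{lemma}

\begin{proof}
Let $k=\lceil12\log n\rceil$. In the \emph{thinned experiment} at level $i$,
each vertex is also declared active, independently with probability $1/k$. A
pair is \emph{present} if its endpoints are active and have equal labels. For a
set $E$ of pairs, let $B_{E,i}$ be $\zeta I$ plus the sum of $a_fa_f\T$ over the
present pairs of $E$. Put
\[
 \Psi(E)=\sum_{i=0}^J\E\ln\det B_{E,i}.
\]
Since $\zeta I\preceq B_{E,i}\preceq(1+\zeta)I$, the values of $\Psi$ lie in an
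interval of length $O(d\log^2n)$.

Start with all pairs. While some $f\in E$ and some $i$ satisfy
\[
 \Pr\bigl(\|a_f\|_{B_{E,i}^{-1}}^2>2^i\tau\mid f\text{ present}\bigr)>1/2,
\]
remove $f$. Subtracting $aa\T$ from $B$ lowers $\ln\det B$ by
$-\ln(1-\|a\|_{B^{-1}}^2)\ge\|a\|_{B^{-1}}^2$. The pair is present with
probability $2^{-i}k^{-2}$, so each removal lowers $\Psi$ by at least
$\tau/(2k^2)$. There are thus $O(d\log^4n/\tau)$ removals, which is at most
$N/1000$ for large $C_0$. Let $E_0$ be the final set.

Fix $f\in E_0$, a level $i$, and a common label for the endpoints of $f$. For
$W\subseteq V\setminus f$, let $\beta(W)$ be the probability that $f$ violates
the bound when only pairs inside $W\cup f$ are used. Removing pairs can only
increase $\|a_f\|_{B^{-1}}$. For a partition $W_1,\dots,W_k$ of $V\setminus f$,
independence of the labels therefore gives
\[
 \beta(V\setminus f)\le\prod_{j=1}^k\beta(W_j)
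 \le\Bigl(\frac1k\sum_{j=1}^k\beta(W_j)\Bigr)^k .
\]
If each vertex chooses its part uniformly, then $W_j$ is distributed as the
active set, and $\E\beta(W_j)\le1/2$ by the stopping rule. Some partition thus
gives $\beta(V\setminus f)\le2^{-k}\le n^{-12}$. Take a union bound over $f$.
\end{proof}

\subsection{Stretching a graph along a path}

The next lemma says that measurements of small leverage obey the same
Poincar\'e inequality as the potential differences in~\eqref{eq:two-sided}.

\begin{lemma}[Stretching]\label{lem:stretch}
Let $E$ be a set of pairs, let $B=\zeta I+\sum_{f\in E}a_fa_f\T$, and suppose
$\|a_f\|_{B^{-1}}^2\le\tau'$ for all $f\in E$. Give the vertices independent
uniform labels $\xi_u\in[\lambda]$. Let $B_\xi$ be defined as $B$, but using only
the pairs $uv\in E$ with $|\xi_u-\xi_v|\le1$. If
$\lambda^9\tau'\ln^2n\le2^{-21}$, then $B\preceq80\lambda^3B_\xi$ with
probability at least $1-n^{-10}$.
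\end{lemma}

\begin{proof}
\emph{Two labels.} Let $F$ be a real function on $[\lambda]^2$, with the uniform
measure. Write $F=G+F^\circ$, where $G(r,s)=g_1(r)+g_2(s)$ and $F^\circ$ has
mean zero in each variable separately. The two parts are orthogonal. Let
$\mathcal D=\{(r,s):|r-s|\le1\}$. Viewed as a bipartite graph, $\mathcal D$
contains a spanning path, formed by the pairs $(r,r)$ and $(r+1,r)$. Each value
of $G$ is an alternating sum of at most $2\lambda$ values of $G$ along this
path. Hence
\[
 \E G^2\le2\lambda^3\,\E[G^2\one_{\mathcal D}]
 \le4\lambda^3\bigl(\E[F^2\one_{\mathcal D}]+\E(F^\circ)^2\bigr).
\]
With $\kappa=5\lambda^3$, we obtain
\begin{equation}\label{eq:poincare}
 \E F^2\le\kappa\,\E[F^2\one_{\mathcal D}]+\kappa\,\E(F^\circ)^2 .
\end{equation}

\emph{Low-degree test vectors.} Change coordinates by $B^{-1/2}$. Now $B=I$ and
$\|a_f\|^2\le\tau'$, and $\zeta I$ becomes a fixed positive definite summand of
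both $B$ and $B_\xi$. Let $y(\xi)\in\R^d$ have degree at most $D$, meaning that
it is a sum of functions of at most $D$ labels each. Its Hoeffding
decomposition~\cite[Section~8.3]{OD14} is $y=\sum_{|S|\le D}y_S$. Here $y_S$
depends only on the labels in $S$ and has mean zero in each of them, so distinct
components are orthogonal.

For $f=uv\in E$, apply~\eqref{eq:poincare} to $F_f=\langle a_f,y\rangle$ as a
function of $(\xi_u,\xi_v)$, and average over the other labels. We have
$F_f^\circ=\sum_{S\supseteq f}\langle a_f,y_S\rangle$. A set $S$ contains at
most $D^2/2$ pairs, so
\[
 \sum_{f\in E}\E(F_f^\circ)^2
 =\sum_S\ \sum_{f\in E,\ f\subseteq S}\E\langle a_f,y_S\rangle^2
 \le\tfrac12D^2\tau'\,\E\|y\|^2 .
\]
Summing~\eqref{eq:poincare} over $f$ and adding the fixed summand gives
$\E\|y\|^2\le\kappa\,\E[y\T B_\xi y]+\frac12\kappa D^2\tau'\,\E\|y\|^2$. Thus
\begin{equation}\label{eq:lowdegree}
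 \E[y\T B_\xi y]\ge\frac{\E\|y\|^2}{2\kappa}
 \qquad\text{whenever }\kappa D^2\tau'\le1 .
\end{equation}

\emph{All test vectors.} Let $q=\lceil48\kappa\ln n\rceil$ and $D=2q$. Then
$\kappa D^2\tau'\le10^4\kappa^3\tau'\ln^2n\le1$. The matrix $M=I-B_\xi$ has
degree at most two and satisfies $0\preceq M\preceq I$. For $0\le j<q$,
apply~\eqref{eq:lowdegree} to the columns of $M^j$ and sum. This gives
\[
 \E\tr M^{2j+2}\le\E\tr M^{2j+1}
 \le\Bigl(1-\frac1{2\kappa}\Bigr)\E\tr M^{2j}.
\]
Hence $\E\tr M^{2q}\le de^{-q/(2\kappa)}$. If $B_\xi$ has an eigenvalue below
$1/(16\kappa)$, then
$\tr M^{2q}\ge(1-\frac1{16\kappa})^{2q}\ge e^{-q/(4\kappa)}$. By Markov's
inequality, this has probability at most $de^{-q/(4\kappa)}\le n^{-10}$.
\end{proof}

\subsection{Following one edge through all scales}

\begin{proof}[Proof of Theorem~\ref{thm:hiding}]
Take $E_0$ from Lemma~\ref{lem:clean}. For $0\le i\le J$, let $\mathcal P_i$ be
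the partition of $\mathbb Z_\ell$ into $2^i$ dyadic arcs of length $2^{J+1-i}$.
Let $\mathcal P_i'$ be its rotation by half an arc. For either partition
$\mathcal P$, let $E(\mathcal P)$ consist of the pairs of $E_0$ with both
positions in one arc, and put
\[
 B(\mathcal P)=\zeta I+\sum_{f\in E(\mathcal P)}a_fa_f\T,
 \qquad A_i=B(\mathcal P_i)+B(\mathcal P_i').
\]
Arcs at level $J$ have length two, so $A_J\preceq2A$.

\emph{Comparing scales.} For $i<J$, let $i'=i+\lceil(J-i)/9\rceil$ and
$\lambda=2^{i'+1-i}$. Fix $\mathcal P\in\{\mathcal P_i,\mathcal P_i'\}$. Reveal
the arc of every vertex, and suppose the conclusion of Lemma~\ref{lem:clean}
holds for these labels. Cut each arc into $\lambda$ equal pieces. The indices of
the pieces containing the vertices are still independent and uniform. Moreover
\[
 \lambda^9\,2^i\tau\le2^{18}\,2^J\tau\le2^{17}\log^{-3}n ,
\]
so Lemma~\ref{lem:stretch} applies with $\tau'=2^i\tau$. Two consecutive pieces
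form an arc of $\mathcal P_{i'}$ or $\mathcal P'_{i'}$. The lemma therefore
gives $B(\mathcal P)\preceq80\lambda^3A_{i'}$.

Let $\mathcal G$ be the event that Lemma~\ref{lem:clean} holds for all
$2(J+1)$ partitions and that all these comparisons hold. It has probability at
least $1-n^{-9}$. On $\mathcal G$ we have
$A_i\preceq1280\cdot8^{i'-i}A_{i'}$. Each step $i\mapsto i'$ multiplies $J-i$ by
at most $8/9$, so $O(\log\log n)$ steps reach $J$. Consequently, on $\mathcal G$,
\begin{equation}\label{eq:scales}
 B(\mathcal P_i)\preceq\Gamma_0\,8^{J-i}A\quad(0\le i\le J),
 \qquad \Gamma_0=\log^{O(1)}n .
\end{equation}
The case $i=0$ proves~\eqref{eq:growth}.

\emph{Decomposing an edge.} The matrix $B_0=B(\mathcal P_0)$ is not random. By
Lemma~\ref{lem:clean}, $\|a_e\|_{B_0^{-1}}^2\le\tau$ for $e\in E_0$. Put
$z=B_0^{-1}a_e$ and $\mu_f=\langle a_f,z\rangle$. Then
\[
 a_e=\zeta z+\sum_{f\in E_0}\mu_fa_f,\qquad
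 \zeta\|z\|^2+\sum_{f\in E_0}\mu_f^2\le\tau .
\]
Define $x_i=2^i\sum_{f\in E(\mathcal P_i)}\mu_fa_f$. We bound each term of
\begin{equation}\label{eq:telescope}
 a_e=(\zeta z+x_J)+\sum_{i=0}^{J-1}(x_i-x_{i+1}).
\end{equation}
A pair of $E_0$ lies in $E(\mathcal P_i)$ with probability $2^{-i}$, and all
pairs of $E(\mathcal P_J)$ are short. By Cauchy--Schwarz,
\[
 \E\|\zeta z+x_J\|_{A^{-1}}^2
 \le\zeta\|z\|^2+4^J\,\E\sum_{f\in E(\mathcal P_J)}\mu_f^2\le\ell\tau .
\]

For $i<J$, let $s_u=\pm1$ record which half of its arc in $\mathcal P_i$
contains $u$. Then
\[
 x_{i+1}-x_i=2^i\sum_{uv\in E(\mathcal P_i)}s_us_v\,\mu_{uv}a_{uv}.
\]
Conditional on the arcs, the products $s_us_v$ are orthonormal. Let
$\mathcal G_i\supseteq\mathcal G$ be the event that Lemma~\ref{lem:clean} holds
for $\mathcal P_i$. It is determined by the arcs, and so
\begin{align*}
 \E\bigl[\one_{\mathcal G_i}\|x_{i+1}-x_i\|_{B(\mathcal P_i)^{-1}}^2\bigr]
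 &=4^i\,\E\Bigl[\one_{\mathcal G_i}\sum_{f\in E(\mathcal P_i)}
      \mu_f^2\,\|a_f\|_{B(\mathcal P_i)^{-1}}^2\Bigr]\\
 &\le4^i\cdot2^i\tau\cdot2^{-i}\tau=4^i\tau^2 .
\end{align*}
By~\eqref{eq:scales},
$\E[\one_{\mathcal G}\|x_{i+1}-x_i\|_{A^{-1}}^2]\le
\Gamma_0\,2^{-i}\ell^3\tau^2$. These bounds decrease geometrically in $i$.
Minkowski's inequality applied to~\eqref{eq:telescope} proves~\eqref{eq:edge}.
\end{proof}

\section{Matching Space Lower Bounds for Arbitrary Algorithms}
\label{sec:lower}

Let $\mathcal W=[n^{-10},n]^N$. A \emph{$d$-dimensional decoder} consists of a
subspace $\mathcal U\subseteq\R^N$ of dimension at most $d$ and an output
distribution $P_y$ for each $y\in\mathcal W$, such that
\[
 \|P_y-P_{y'}\|_{\rm TV}\le0.01\qquad\text{whenever }y-y'\perp\mathcal U .
\]
A \emph{random decoder} is a distribution over such objects that does not depend
on $y$. A linear sketch with $d$ measurements is an example, with $\mathcal U$
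its row space.

\subsection{From memory states to a subspace}

\begin{lemma}[Streaming algorithms give decoders]\label{lem:reduction}
Suppose an algorithm with $S\le n^{1.9}$ bits outputs an $\alpha$-approximation
with probability at least $2/3$ on the streams of Theorem~\ref{thm:lower}. Then
a random $O(S+\log n)$-dimensional decoder outputs an
$\alpha(1+5n^{-3})$-approximation of each $y\in\mathcal W$ with probability at
least $2/3-o(1)$.
\end{lemma}

\begin{proof}
\emph{The stream.} Let $T=n^3$ and $Q=n^{19}$. Draw independent vectors
$X_1,\dots,X_T$ from $\gamma=\mathcal N(0,Q^2I_N)$ and $g$ from
$\mathcal N(0,I_N)$. Put $Z=\sum_iX_i$. Block $i$ of the stream adds the vector
$\lfloor X_i\rfloor+nQ\one$, one coordinate at a time. A last block adds
\[
 \lfloor n^{16}y+g-Z\rfloor-TnQ\one .
\]
Except with exponentially small probability, $\|X_i\|_\infty\le nQ$ for all $i$
and $\|g\|_\infty\le n$. The stream is then legal, and every final weight is
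within $2n^3$ of $n^{16}y_f\ge n^6$. A correct output, divided by
$(1-2n^{-3})n^{16}$, is thus an $\alpha(1+5n^{-3})$-approximation of $y$. On
illegal updates we extend the algorithm arbitrarily within its state set.

\emph{Conditioning on states.} Fix the algorithm's coins and its states after
each of the first $T$ blocks. These data do not depend on $y$, and they form the
randomness of the decoder. Given them, the $X_i$ are independent. The law $p_i$
of $X_i$ is $\gamma$ conditioned on the set $\Omega_i$ of vectors causing the
observed transition. There are at most $2^S$ possible next states. So with
probability at least $1-1/n$,
\begin{equation}\label{eq:dense}
 \gamma(\Omega_i)\ge2^{-S}n^{-4}\qquad\text{for all }i .
\end{equation}
If~\eqref{eq:dense} fails, use $\mathcal U=0$ and a constant output. Otherwise,
let $P_y$ be the conditional law of the rescaled output. This output is a fixed
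function of $n^{16}y+g-Z$.

\emph{The subspace.} Write $\hat p(\theta)=\E_{X\sim p}
e^{\mathrm i\langle\theta,X\rangle}$, and let
\[
 \Theta=\Bigl\{\theta\in\R^N:\prod_{i=1}^T|\hat p_i(\theta)|\ge e^{-T/100}\Bigr\}.
\]
Choose $\theta_1,\theta_2,\ldots\in\Theta$ greedily, each at distance more than
$3/Q$ from the span of its predecessors. The process stops at some $\theta_k$.
Let $\mathcal U$ be the span of these vectors. All of $\Theta$ is within
distance $3/Q$ of $\mathcal U$.

To bound $k$, note that $\sum_i(1-|\hat p_i(\theta_j)|)\le T/100$ for each $j$.
Some $i$ therefore has $\sum_j|\hat p_i(\theta_j)|\ge0.99k$. For suitable phases
$\varphi_j$, the function
$F(X)=\sum_j\cos(\langle\theta_j,X\rangle-\varphi_j)$ has $\E_{p_i}F\ge0.99k$.
Under $\gamma$, conditional on the earlier inner products,
$\langle\theta_j,X\rangle$ is Gaussian with variance at least $9$. The
conditional mean of the $j$th cosine is then at most $e^{-9/2}$. Since
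$e^r\le\cosh1+r\sinh1$ on $[-1,1]$,
\[
 \E_\gamma e^F\le(\cosh1+e^{-9/2}\sinh1)^k\le e^{0.45k}.
\]
By Jensen's inequality,
$e^{0.99k}\le\E_{p_i}e^F\le e^{0.45k}/\gamma(\Omega_i)$. Together
with~\eqref{eq:dense}, this gives $k=O(S+\log n)$.

\emph{Shifts orthogonal to the subspace.} Let $y-y'\perp\mathcal U$ and
$h=n^{16}(y-y')$, so that $\|h\|\le n^{18}$. Every $\theta\in\Theta$ satisfies
$|\langle\theta,h\rangle|\le\eta$, where $\eta=3/n$. Let $q$ be the conditional
density of $g-Z$. It suffices to prove $\|q(\cdot-h)-q\|_1=o(1)$.

Fix a real Schwartz function $\psi$ on $\R$ with $0\le\hat\psi\le1$ and
$\hat\psi=1$ on $[-1,1]$. Put $q_1(x)=\int q(x-rh)\,\eta\psi(\eta r)\,dr$. Then
\[
 \|q_1(\cdot-h)-q_1\|_1\le\eta\|\psi'\|_1=O(1/n).
\]
We have $\hat q_1(\theta)=\hat q(\theta)\hat\psi(\langle\theta,h\rangle/\eta)$,
so $\hat q_1=\hat q$ on $\Theta$. Outside $\Theta$,
$|\hat q(\theta)|\le e^{-T/100}e^{-\|\theta\|^2/2}$. Fourier inversion gives
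$\|q-q_1\|_\infty\le e^{-T/100}$. The box $[-n^{24},n^{24}]^N$ has volume
$e^{O(n^2\log n)}$, while $T=n^3$. Hence the integral of $|q(\cdot-h)-q|$ over
this box is $O(1/n)$. Finally, \eqref{eq:dense} and $S\le n^{1.9}$ give
$\Pr_{p_i}(\|X_i\|_\infty>nQ)\le2Ne^{-n^2/2}2^Sn^4=e^{-\Omega(n^2)}$. Both
densities therefore have mass $o(1)$ outside the box.
\end{proof}

\subsection{The lower bound at every accuracy level}

\begin{proposition}[Lower bound for decoders]\label{prop:decoder}
Suppose a random $d$-dimensional decoder succeeds with probability at least
$0.6$ on every $y\in\mathcal W$.
\begin{enumerate}
\item If it outputs $\alpha$-approximations, where $2\le\alpha\le2\sqrt n$, then
$d=\tOm(n^{6/5}\alpha^{-2/5})$.
\item If it outputs $(1+\epsilon)$-approximations, where
$n^{-1/2}\le\epsilon\le2$, then $d=\tOm(n^{6/5}\epsilon^{-4/5})$.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Parameters.} Let $\Lambda=10\sqrt{\ln n}$, and let $c_1>0$ be a small
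absolute constant. In part~1, put $K=1$ and $\rho=c_1/(\Lambda\alpha)$. In
part~2, put $K=\rho=\lfloor(c_1/(\Lambda\epsilon))^2\rfloor$. If this integer is
zero, then $1/\epsilon=O(\Lambda)$, and part~2 follows from part~1 with
$\alpha=3$. We may therefore assume $1/n\le\rho\le n$.

Both parts follow once we rule out
$d=\lfloor n^{6/5}\rho^{2/5}/\log^Cn\rfloor$ for a large constant $C$. Let
$\ell$ be the power of two with
\[
 (n^2/\rho)^{2/5}\le\ell<2(n^2/\rho)^{2/5},\qquad\text{and put }t=\ell^{-1/2}.
\]
Then $n^{2/5}\le\ell\le2n^{6/5}$, $\ell\tau\le2C_0\log^{4-C}n$, and
$n^2/\ell^3\le\rho t$. We construct an input distribution, independent of the
decoder, that lies in $\mathcal W$ with probability $1-o(1)$. We show that every
fixed decoder succeeds on it with probability at most $0.53+o(1)$, which is a
contradiction. Enlarge the decoder's subspace to dimension $d$, take an
orthonormal basis as the rows of $\Phi$, and apply Theorem~\ref{thm:hiding}.

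\emph{The layout.} Draw the positions $\pi$ and $K$ independent uniform pairs
$f_1,\dots,f_K$. Put $D_f=\zeta+\one[f\text{ short}]$, and regard $D$ as a
diagonal matrix, so that $A=\Phi D\Phi\T$. Let $\phi_u$ be the point of the unit
circle at a fraction $\pi(u)/\ell$ of a full turn, and define
\[
 \delta_{uv}=\|\phi_u-\phi_v\|^2\le4,\qquad
 \mathcal E(y)=\sum_fy_f\delta_f .
\]
The quantity $\mathcal E(y)$ is a sum of two values of the quadratic form $L_y$.
So if $\mathcal E(y')>\alpha\,\mathcal E(y)$, no output is an
$\alpha$-approximation of both $y$ and $y'$.

Let $m\in\mathbb Z^N$ count the occurrences of each pair among the $f_j$. Let
$m'$ be $m$ with the coordinates outside $E_0$ set to zero, and put $x=\Phi m'$.
Thus $x$ is a sum of $K$ independent vectors with mean
$\bar a=N^{-1}\sum_{f\in E_0}a_f$. By Cauchy--Schwarz and~\eqref{eq:growth},
$\|\bar a\|_{A^{-1}}^2\le\Gamma\ell^3/N$ on $\mathcal G$. Using~\eqref{eq:edge}
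for the diagonal terms,
\[
 \frac{t^2}K\,\E\bigl[\one_{\mathcal G}\|x\|_{A^{-1}}^2\bigr]
 \le\Gamma\Bigl(\tau+(\ell\tau)^2+\frac{(K-1)\ell^2}N\Bigr)=o(1).
\]
The first two terms are small when $C$ is large. The last vanishes in part~1,
and in part~2 we have $K\ell^2\le4K^{1/5}n^{8/5}\le4n^{9/5}$.

Choose an absolute $c_0>0$ with $\Pr(\delta_f<c_0)\le0.002$ for a fixed pair
$f$. By Markov's inequality, the layout has all of the following properties with
probability at least $0.98$:
\begin{enumerate}
\item[(i)] $\|x\|_{A^{-1}}\le\sqrt K/(100t)$;
\item[(ii)] at most $150n^2/\ell$ pairs are short;
\item[(iii)] at least half of the indices $j$ have $f_j\in E_0$ and
$\delta_{f_j}\ge c_0$.
\end{enumerate}
Fix such a layout. Short pairs have $\delta_f\le40/\ell^2$, and the
contribution of $\zeta$ is negligible. So (ii) gives
\begin{equation}\label{eq:baseline}
 \sum_f\sqrt{D_f}\,\delta_f=O(\rho t),\qquad
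 \sum_fD_f\delta_f^2=O(\rho t/\ell^2).
\end{equation}
Put $\mu=D\Phi\T A^{-1}x$. Then
\begin{equation}\label{eq:kernel}
 \Phi(m'-\mu)=0,\qquad
 \|D^{-1/2}\mu\|=\|x\|_{A^{-1}}\le\frac{\sqrt K}{100t}.
\end{equation}

Below, $g$ is a standard Gaussian vector in $\R^N$. Call it \emph{typical} if
$\|g\|_\infty\le\Lambda/2$, which has probability $1-o(1)$. Let $s(y)$ be the
decoder's success probability at $y$, taken to be zero outside $\mathcal W$. We
use that shifting a standard Gaussian vector by $h$ changes its law by at most
$\|h\|/2$ in total variation.

\emph{Part 1.} Let $y_f=\sqrt{D_f}(\Lambda+g_f)$. The input is $y$ or $y+tm$,
each with probability $1/2$. By (iii), $m'=m$. Put $h=t(m-\mu)$, which lies in
the kernel of $\Phi$. For typical $g$, \eqref{eq:kernel} shows that $y$,
$y-t\mu$ and $y+h$ all lie in $\mathcal W$. Moreover
\[
 \mathcal E(y)=O(\Lambda\rho t)=O(c_1t/\alpha),\qquad
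 \mathcal E(y+h)\ge t\,\mathcal E(m)\ge c_0t .
\]
For small $c_1$, no output is valid for both, so $s(y)+s(y+h)\le1.01$.
By~\eqref{eq:kernel}, the laws of $y+h$ and $y+tm$ differ by at most $0.01$ in
total variation. The success probability given the layout is thus at most
$0.51+o(1)$.

\emph{Part 2.} Put $\sigma_f^2=D_f+t^2m_f$. The input is
$y_f=\sigma_f(\Lambda+g_f)$. Let
\[
 h=\frac t{100\sqrt K}(m'-\mu),
\]
again a kernel vector. We have $\sum_f(m'_f/\sigma_f)^2\le K/t^2$. Together
with~\eqref{eq:kernel}, this gives $(\sum_fh_f^2/\sigma_f^2)^{1/2}\le1/50$. So
the laws of $y$ and $y+h$ differ by at most $0.01$, and for typical $g$ both
vectors lie in $\mathcal W$. Since $\sigma_f\le\sqrt{D_f}+tm_f$ and $\rho=K$,
\eqref{eq:baseline} gives $\mathcal E(y)=O(\Lambda Kt)$ for typical $g$.

By (iii), $\mathcal E(m')\ge c_0K/2$. By Cauchy--Schwarz, \eqref{eq:baseline}
and~\eqref{eq:kernel},
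\[
 |\mathcal E(\mu)|
 =O\Bigl(\frac{\sqrt K}t\cdot\frac{\sqrt{Kt}}\ell\Bigr)
 =O(K\ell^{-3/4})=o(K).
\]
Hence $\mathcal E(h)=\Omega(t\sqrt K)$, and
\[
 \frac{\mathcal E(h)}{\mathcal E(y)}
 =\Omega\Bigl(\frac1{\Lambda\sqrt K}\Bigr)=\Omega(\epsilon/c_1).
\]
For small $c_1$ this exceeds $\epsilon$. Thus $s(y)+s(y+h)\le1.01$ for typical
$g$, and the success probability given the layout is again at most $0.51+o(1)$.

In both parts, the remaining layouts contribute at most $0.02$.
\end{proof}

\begin{proof}[Proofs of Theorems~\ref{thm:lower} and~\ref{thm:linear}]
Proposition~\ref{prop:decoder} applies directly to linear sketches. Its bounds
are at most $n^{1.6}$, so for a streaming algorithm we may assume
$S\le n^{1.9}$. Lemma~\ref{lem:reduction} then gives a decoder of dimension
$O(S+\log n)$ with factor at most $1+2\epsilon$ or $2\alpha$, and the
proposition applies again.

For the term $n\epsilon^{-2}$ we use the theorem of Andoni et al.~\cite{ACK16}:
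for $\epsilon\ge n^{-1/2}$, a randomized summary of an unweighted graph that,
with high constant probability, determines all cut values within a factor
$1+\epsilon$ needs $\Omega(n/\epsilon^2)$ bits. The final states of a constant
number of independent runs form such a summary, by taking the median for each
cut.
\end{proof}

\appendix

\section{Auxiliary Probability Facts}

\begin{fact}[Matrix sampling~\cite{Tropp12}]\label{fact:sampling}
Let $0<\eta\le1$ and $M\succeq0$. Let $Y_f$ be independent random positive
semidefinite matrices of dimension at most $n$, with $\sum_f\E Y_f\preceq M$ and
$Y_f\preceq\eta^2M/(C\log n)$. With probability at least $1-n^{-20}$,
\[
 -\eta M\preceq\sum_f(Y_f-\E Y_f)\preceq\eta M .
\]
\end{fact}

The same conclusion holds under $O(\log n)$-wise independence. Indeed, it
follows by Markov's inequality from a trace moment of order $O(\log n)$, and that
moment is the same as under full independence; see~\cite{DMVZ20}.

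\begin{fact}[CountSketch~\cite{CCF04}]\label{fact:count}
For each $m\ge1$ there is a random $\{0,\pm1\}$ matrix $S$ with $O(m\log n)$
rows and $N$ columns, described by $O(\log^2n)$ bits, with the following
property. For each fixed $z\in\R^N$, with probability at least $1-n^{-20}$, the
vector $Sz$ yields estimates of all coordinates of $z$ with error at most
$\|z_{-m}\|/\sqrt m$. Here $z_{-m}$ is $z$ with its $m$ entries of largest
magnitude set to zero.
\end{fact}

\section{Implementation of Squared-Weight Recovery}
\label{app:square}

\begin{proof}[Proof of Lemma~\ref{lem:square}]
Let $M=L_{x^2}$, and fix a bound $\gamma_0=n^{O(1)}$ on $\|M\|$, with
$\gamma_0\ge n$. Put $\gamma_i=2^{-i}\gamma_0$ and $M_i=M+\gamma_iI$ for
$0\le i\le T$, where $T=O(\log n)$ is chosen so that $\gamma_T\le n^{-2}$. Let
\[
 J=\lceil\log\gamma_0\rceil,\qquad D=8(2J+1),\qquad \rho=1/(CD\log n).
\]
We compute matrices with $M_i\preceq\tilde M_i\preceq DM_i$, starting from
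$\tilde M_0=2\gamma_0I$.

\emph{Measurements.} Each step $i\ge1$ uses fresh randomness. For
$0\le j\le J$, independently draw an $O(\log n)$-wise independent sample $F_j$
of the pairs at rate $2^{-j}$, and a matrix $S_j$ from Fact~\ref{fact:count}
with $m=\lceil C\rho^{-1}\log n\rceil$. Let $Z_j$ have rows
$\one[f\in F_j]\,x_f\chi_f\T$. We store $S_jZ_j$. Its row $r$ is the vector of
column sums for the sign pattern
$\Sigma_{vu}=(S_j)_{r,uv}\one[uv\in F_j]\,\chi_{uv}(u)$.

\emph{Estimating weights.} Write $\tilde M=\tilde M_{i-1}$, so
$M_i\preceq\tilde M\preceq2DM_i$. For a pair $f$, put
\[
 \phi=\tilde M^{-1}\chi_f,\qquad r_f=\chi_f\T\phi,\qquad
 \beta_{f,j}=\sqrt{\rho\,2^{-j}/r_f}.
\]
The vector $z=Z_j\phi$ has $z_f=\one[f\in F_j]\,x_fr_f$, and we know $S_jz$.
Before sampling, the squares of its entries sum to $\phi\T M\phi\le r_f$. At
most $2^j$ of them exceed $2^{-j}r_f$. By the scalar case of
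Fact~\ref{fact:sampling}, only $O(\log n)$ of those are sampled, and the other
sampled squares sum to $O(2^{-j}r_f\log n)$. Fact~\ref{fact:count} therefore
estimates $z_f/r_f$ within $\beta_{f,j}/8$. Subtract $\beta_{f,j}/8$ from the
estimate and take the positive part. The result $\tilde x_{f,j}$ is zero if
$f\notin F_j$, and otherwise lies in $[x_f-\beta_{f,j}/4,\,x_f]$.

\emph{The next matrix.} Define
\[
 \tilde M_i=8\Bigl(\gamma_iI+\sum_f\tilde x_{f,0}^2\,\chi_f\chi_f\T
 +\sum_{j=1}^J2^j\sum_f\min\{\tilde x_{f,j},\beta_{f,j}\}^2\chi_f\chi_f\T\Bigr).
\]
Note that
\begin{equation}\label{eq:small-term}
 2^j\beta_{f,j}^2\chi_f\chi_f\T=\frac\rho{r_f}\chi_f\chi_f\T
 \preceq\rho\tilde M\preceq\frac{2M_i}{C\log n}.
\end{equation}
For $j\ge1$, the $j$th summand is at most
$\sum_{f\in F_j}2^j\min\{x_f,\beta_{f,j}\}^2\chi_f\chi_f\T$. This is at most
$2M_i$ by Fact~\ref{fact:sampling}. Hence $\tilde M_i\preceq DM_i$.

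For the other direction, let $j(f)$ be the least $j\ge0$ with
$x_f>\beta_{f,j+1}$, for each edge $f$. We have $r_f\ge1/(D\gamma_0)$, so
$\beta_{f,J+1}<1\le x_f$ and $j(f)\le J$. If $f\in F_{j(f)}$, then
$\tilde x_{f,j(f)}\ge x_f/2$. If $j(f)\ge1$, then also
$x_f\le\beta_{f,j(f)}$. Therefore
\[
 \tilde M_i\succeq2\Bigl(\gamma_iI+
 \sum_f2^{j(f)}\one[f\in F_{j(f)}]\,x_f^2\chi_f\chi_f\T\Bigr).
\]
The matrix in parentheses has mean $M_i$. Its terms with $j(f)=0$ are not
random, and the others are bounded by~\eqref{eq:small-term}. By
Fact~\ref{fact:sampling} it is at least $M_i/2$, so $\tilde M_i\succeq M_i$.

\emph{Output.} In step $T$, output $\hat x_f=\lceil\tilde x_{f,0}\rceil\le x_f$.
A Laplacian with integer weights has all nonzero eigenvalues at least $n^{-2}$.
Thus every edge satisfies
$r_f\ge\chi_f\T M_T^{-1}\chi_f/(2D)\ge R_{x^2}(f)/(4D)$. A square-heavy edge has
$x_f^2r_f\ge1/(8D)\ge\rho$. This means $x_f\ge\beta_{f,0}$, and so
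$\hat x_f\ge x_f/2$. The proof uses $\tO(n^2)$ events, each failing with
probability at most $n^{-20}$.
\end{proof}

\section{Detailed Comparison with Prior Work}

\paragraph{Two-sided measurements.}
Identity~\eqref{eq:two-sided} is the real, antisymmetric form of the cut
identity of Chao, Cen, Ma and Wang~\cite{CCMW26}. They take $H$ to be a binary
syndrome matrix and recover sparse cuts exactly, in order to build spanning
forests. They do not consider edge weights or potentials. Here vertex summaries of
the same form appear in Section~\ref{sec:algorithm}, and Section~\ref{sec:hiding}
can be read as a converse to the identity.

\paragraph{The algorithm.}
The exponent $6/5$ and the plan of finding important edges in the squared graph
after sampling vertices are due to Chen, Khanna and Li~\cite{CKL22}. Our pairs of
buckets play the role of their vertex samples. The improved dependence on
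$\epsilon$ comes from Lemma~\ref{lem:flow}, which needs only constant accuracy
inside each sample. Alternating between removing important edges and halving the
rest follows Koutis and Xu~\cite{KX16} and~\cite{CKL22}. The regularized chain
and the use of heavy hitters in Appendix~\ref{app:square} are
from~\cite{KLMMS17}.

\paragraph{The hard distribution.}
A random thick cycle with a planted long edge was proposed by Filtser, Kapralov
and Nouri as a hard instance for sketching spanners~\cite{FKN21}. Chen, Khanna
and Li analyzed a version with Gaussian weights against incidence
sketches~\cite{CKL22}. To our knowledge, Theorem~\ref{thm:hiding} is new. Both
its validity for arbitrary measurements and its quadratic dependence on their
number are needed for the exponent $6/5$. The Hoeffding decomposition, the trace
method and log-determinant potentials are standard tools.

\paragraph{From streams to sketches.}
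General reductions from turnstile algorithms to linear sketches are due to Li,
Nguyen and Woodruff~\cite{LNW14} and Ai, Hu, Li and Woodruff~\cite{AHLW16}. They
need very long streams. Conditioning on the states between many random blocks
and passing to their common large Fourier coefficients is the approach of
Hosseini, Lovett and Yaroslavtsev~\cite{HLY19}. Jiang, Liu and Yu give a Fourier
reduction for streams of polynomial length~\cite{JLY26}.
Lemma~\ref{lem:reduction} is a self-contained version of this approach. It is
short because our problem tolerates a small perturbation of every weight.

\begin{thebibliography}{99}

\bibitem{AGM12} K.~J. Ahn, S.~Guha and A.~McGregor.
Graph sketches: sparsification, spanners, and subgraphs. PODS, 2012.

\bibitem{AHLW16} Y.~Ai, W.~Hu, Y.~Li and D.~P. Woodruff.
New characterizations in turnstile streams with applications. CCC, 2016.

\bibitem{ACK16} A.~Andoni, J.~Chen, R.~Krauthgamer, B.~Qin, D.~P. Woodruff and
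Q.~Zhang. On sketching quadratic forms. ITCS, 2016.

\bibitem{BSS12} J.~Batson, D.~A. Spielman and N.~Srivastava.
Twice-Ramanujan sparsifiers. \emph{SIAM J. Comput.} 41(6), 2012.

\bibitem{CCMW26} Z.~Chao, J.~Cen, H.~Ma and H.~Wang.
Space-optimal algorithms for spanning forests in dynamic streams at every
confidence level: with and without deletion constraints. arXiv:2611.04365, 2026.

\bibitem{CCF04} M.~Charikar, K.~Chen and M.~Farach-Colton.
Finding frequent items in data streams. \emph{Theoret. Comput. Sci.} 312(1),
2004.

\bibitem{CKL22} Y.~Chen, S.~Khanna and H.~Li.
On weighted graph sparsification by linear sketching. FOCS, 2022.

\bibitem{DMVZ20} D.~Doron, J.~Murtagh, S.~Vadhan and D.~Zuckerman.
Spectral sparsification via bounded-independence sampling. ICALP, 2020.

\bibitem{FKN21} A.~Filtser, M.~Kapralov and N.~Nouri.
Graph spanners by sketching in dynamic streams and the simultaneous
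communication model. SODA, 2021.

\bibitem{HLY19} K.~Hosseini, S.~Lovett and G.~Yaroslavtsev.
Optimality of linear sketching under modular updates. CCC, 2019.

\bibitem{JLY26} C.~Jiang, Y.~Liu and H.~Yu.
Turnstile streaming algorithms might (still) as well be linear sketches, for
polynomial-length streams. Preprint, 2026.

\bibitem{KLMMS17} M.~Kapralov, Y.~T. Lee, C.~Musco, C.~Musco and A.~Sidford.
Single pass spectral sparsification in dynamic streams.
\emph{SIAM J. Comput.} 46(1), 2017.

\bibitem{KX16} I.~Koutis and S.~C. Xu.
Simple parallel and distributed algorithms for spectral graph sparsification.
\emph{ACM Trans. Parallel Comput.} 3(2), 2016.

\bibitem{LNW14} Y.~Li, H.~L. Nguyen and D.~P. Woodruff.
Turnstile streaming algorithms might as well be linear sketches. STOC, 2014.

\bibitem{LMW26} H.~Lin, V.~Mirrokni and D.~P. Woodruff.
Near-optimal space and time cut sparsification in turnstile streams.
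arXiv:2611.03604, 2026.

\bibitem{OD14} R.~O'Donnell. \emph{Analysis of Boolean Functions}.
Cambridge University Press, 2014.

\bibitem{ST11} D.~A. Spielman and S.-H. Teng.
Spectral sparsification of graphs. \emph{SIAM J. Comput.} 40(4), 2011.

\bibitem{Tropp12} J.~A. Tropp.
User-friendly tail bounds for sums of random matrices.
\emph{Found. Comput. Math.} 12(4), 2012.

\end{thebibliography}
\end{document}
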